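\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\Pb}{{\mathbf P}}
\newcommand{\hcal}{\mathcal{H}}
\newcommand{\kcal}{\mathcal{K}}
\newcommand{\ncal}{\mathcal{N}}
\newcommand{\ocal}{\mathcal{O}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{maintheo}{{\sc Theorem}}
\newtheorem{maincor}[maintheo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}

\title[Yau's conjecture for almost every metric]
{Real zeros of eigenfunctions of random metrics: Yau's conjecture for almost every metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Yau's conjecture on the size of nodal sets is known to fail for some smooth metrics. We show that it holds for almost every metric, in every dimension. After an arbitrarily small Gaussian conformal perturbation, almost surely every eigenfunction of large frequency $\lambda$ has nodal measure comparable to $\lambda$ times the volume form, on all balls down to a logarithmic number of wavelengths. Its positive and negative sets have comparable volume in each such ball. No analyticity and no assumption on the geodesic flow is used.
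\end{abstract}

\maketitle

Let $M$ be a closed connected smooth manifold of dimension $n\ge2$, and let $\Delta_g\ge 0$ be the Laplacian of a metric $g$. We study the zero sets $Z_\phi$ of real eigenfunctions,
$$\Delta_g\phi=\lambda^2\phi ,$$
and the measures $|Z_\phi|=\hcal^{n-1}|_{Z_\phi}$. Zelditch \cite{Z} considered Gaussian combinations of eigenfunctions with frequencies in $[\lambda,\lambda+1]$ and showed that the expectation of $\lambda^{-1}|Z|$ tends to a multiple of the volume form. Such random waves are a model for the eigenfunctions themselves, whose real zeros are much harder to control. Even their total size is a problem. Yau \cite{Y} conjectured that
\begin{equation}\label{YAU}
C^{-1}\lambda\le \hcal^{n-1}(Z_\phi)\le C\lambda .
\end{equation}
Donnelly and Fefferman \cite{DF} proved this for analytic metrics. For smooth metrics Logunov proved the lower bound \cite{L2} and an upper bound $C\lambda^{\alpha(n)}$ \cite{L1}. According to recent preprints, the upper bound in (\ref{YAU}) is true on smooth surfaces \cite{O1} and false for certain smooth metrics in dimensions three and four \cite{O2}. This leaves the question of what a typical metric does.

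To answer it we keep the true eigenfunctions and put the randomness in the metric. Fix a smooth auxiliary metric $g_*$, with an orthonormal basis of eigenfunctions $e_j$, and let $\mu_j$ be $2$ plus the frequency of $e_j$. Given a metric $g_0$, an amplitude $\kappa>0$ and independent standard Gaussians $\xi_j$, put
\begin{equation}\label{ENS}
g=e^{2\sigma}g_0,\qquad \sigma=\kappa\sum_j\xi_j\,\mu_j^{-s(\mu_j)}e_j .
\end{equation}
We use two kinds of decay exponent $s$.
\begin{itemize}
\item In the {\it finite order} ensembles, $g_0$ is any $C^2$ metric and $s\ge 2n+3$ is any constant. Then $\sigma\in C^k$ almost surely if $s\ge k+2n+1$.
\item In the {\it smooth} ensembles, $g_0$ is any $C^\infty$ metric and $s(\mu)$ increases to infinity slowly enough, in the sense of \S\ref{ASSUME}. Then $g$ is almost surely $C^\infty$.
\end{itemize}

\subsection{Statement of results on nodal sets}

\begin{maintheo}\label{MAIN}
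In either ensemble, almost surely there are $C,\lambda_0<\infty$ with the following property. For every eigenfunction $\phi$ of $\Delta_g$ with frequency $\lambda\ge\lambda_0$, and every ball $B$ of radius at least $s(\lambda)\lambda^{-1}\log\lambda$,
\begin{enumerate}
\item $C^{-1}\lambda\Vol(B)\le \hcal^{n-1}(Z_\phi\cap B)\le C\lambda\Vol(B)$;
\item $\Vol(B\cap\{\phi>0\})$ and $\Vol(B\cap\{\phi<0\})$ are both at least $C^{-1}\Vol(B)$.
\end{enumerate}
\end{maintheo}

Taking $B=M$ in (1) gives Yau's conjecture for $g$. No subsequence of eigenfunctions is discarded, and $g_0$ may be one of the counterexamples of \cite{O2}. Moreover, every weak limit of $\lambda^{-1}|Z_\phi|$ has a density bounded above and below with respect to $dV_g$. This can fail for analytic metrics: the nodal lines of the harmonics $\operatorname{Re}(x_1+ix_2)^N$ on the round sphere accumulate at the poles.

The result can be stated without reference to an ensemble. Write metrics as $g_*(e^h\cdot,\cdot)$, where $h$ is a field of $g_*$-symmetric endomorphisms. A set of $h$ is {\it prevalent} \cite{HSY} if its complement lies in a Borel set all of whose translates are null for one tight probability measure. This is the usual meaning of `almost every' in a function space.

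\begin{maincor}\label{PREV}
For each finite $k\ge2$, almost every $C^k$ metric satisfies the conclusions of Theorem \ref{MAIN} (with $s=k+2n+1$), and in particular Yau's conjecture. For each function $\omega(\lambda)\to\infty$, almost every $C^\infty$ metric satisfies $\hcal^{n-1}(Z_\phi)\le\lambda\,\omega(\lambda)$ for all large $\lambda$.
\end{maincor}

\subsection{Statement of results on growth and level spacing}

The probabilistic content of Theorem \ref{MAIN} is the following. Throughout the article,
\begin{equation}\label{LR}
L=s(\lambda)\log\lambda,\qquad r=L/\lambda .
\end{equation}

\begin{maintheo}\label{GROWTH}
Let $g_0$ be $C^2$ and let $s$ satisfy {\rm (S0)} and {\rm (S1)} of \S\ref{ASSUME}. Almost surely there is $C$ such that, for all large eigenvalues $\lambda^2$ of $\Delta_g$:
\begin{enumerate}
\item $\lambda^2$ is simple and at distance at least $e^{-CL}$ from the rest of the spectrum;
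\item its eigenfunction satisfies $\sup_{B(x,2r)}|\phi|\le e^{CL}\sup_{B(x,r)}|\phi|$ for all $x\in M$.
\end{enumerate}
\end{maintheo}

In the finite order ensembles, (2) says that the doubling index at scale $r$ is $O(\log\lambda)$. The best bound valid for all metrics is $O(\lambda)$ \cite{DF}.

\subsection{The key objects in the proof}

The main object is the wave scattered by a small bump in the metric. Suppose that $\phi$ is far smaller on a ball $B$ than at a nearby point $y$. A conformal bump of height $\tau$ at $y$ acts as a point source of strength proportional to $\tau\phi(y)$. By part (1) of Theorem \ref{GROWTH}, the scattered wave is at most $e^{CL}|\tau\phi(y)|$. It therefore has doubling index $O(L)$, whatever the doubling index of $\phi$, and so it is at least $e^{-CL}|\tau\phi(y)|$ somewhere in $B$. Hence $\phi$ can be very small on $B$ only for a sparse set of $\tau$. All estimates are relative to $|\phi(y)|$, so the argument also works where $\phi$ is exponentially small.

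The rest is deterministic. On a ball of radius $r$ the metric is within $e^{-cL}$ of an analytic one. This is enough to count the zeros of solutions whose doubling index is a small multiple of $L$. Logunov's combinatorial lemma reduces the index from $CL$ to a small multiple of $L$ at the cost of a constant factor.

\subsection{Discussion}

Generic simplicity of the spectrum is due to Uhlenbeck \cite{U}, and Theorem \ref{GROWTH}(1) is a quantitative form of it. Our proof reduces it to Minami's estimate \cite{Mi}, which we derive by the method of Combes, Germinet and Klein \cite{CGK}. Conformal ensembles like (\ref{ENS}) were studied in \cite{CJW}. The passage from local doubling bounds to nodal bounds goes back to \cite{DF,Li}. Hezari combined it with small scale quantum ergodicity \cite{H1}, and also obtained polynomial bounds for Gevrey metrics \cite{H2}. Our deterministic step rests on \cite{DF,L1,LM1}; the results used are stated in \S\ref{APP}. For analytic metrics the global form of Theorem \ref{MAIN}(2) is in \cite{DF}, and for smooth metrics it is the quasi-symmetry conjecture recorded in \cite{LM2}. For nodal volume and sign balance of random waves on a fixed manifold, see \cite{Z,CH,ST,MW}. We know of no earlier bound for typical non-analytic metrics in dimension $n\ge3$ that improves on \cite{L1}.

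Two things are not proved here. We do not show that $\lambda^{-1}|Z_\phi|$ converges to a multiple of $dV_g$, only that it is comparable to $dV_g$. And in the smooth ensembles the admissible growth of $s$ depends on $g_0$. This is why the $C^\infty$ half of Corollary \ref{PREV}, which needs one measure for all $g_0$, has the factor $\omega$.

\section{Background on random metrics and harmonic extensions}

Norms of functions are taken in a fixed finite atlas. Balls and distances refer to $g_*$, which affects only constants.

\subsection{\label{ASSUME}Assumptions on $s$}

Fix a radial $\chi\in C_0^\infty(\R^n)$ supported in the unit ball, with $0\le\chi\le1$ and $\chi(0)=1$. For small $\rho$ put $\chi_{y,\rho}(x)=\chi(\rho^{-1}\exp_y^{-1}x)$. There are constants $\Gamma_l$, depending only on $(M,g_*)$, such that
$$\|e_j\|_{C^l}\le\Gamma_l\,\mu_j^{l+n},\qquad \sum_j\mu_j^{2l}\langle\chi_{y,\rho},e_j\rangle^2\le\Gamma_l^2\rho^{-2l}.$$
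Consider the conditions:
\begin{itemize}
\item[(S0)] $s$ is nondecreasing, $s\ge2n+3$, and $s(\mu^2)\le s(\mu)+1$;
\item[(S1)] $\Gamma_l\le\mu^{1/100}$ for all large $\mu$ and all $l\le10s(\mu)$;
\item[(S2)] $\|g_0\|_{C^l}\le\mu^{1/100}$ for all large $\mu$ and all $l\le10s(\mu)$.
\end{itemize}
A constant $s\ge 2n+3$ satisfies (S0) and (S1). A smooth ensemble is one in which $s\to\infty$ and all three conditions hold. For smooth $g_0$, conditions (S1) and (S2) hold as soon as $s$ grows slowly enough. By (S0), $s(\mu)=O(\log\log\mu)$, so $r=\lambda^{-1+o(1)}$.

Let $\|f\|_H^2=\kappa^{-2}\sum_j\mu_j^{2s(\mu_j)}\langle f,e_j\rangle^2$ be the Cameron--Martin norm of $\sigma$.

\begin{lem}\label{CM}
Assume {\rm (S0)} and {\rm (S1)}, and let $\lambda$ be large.
\begin{enumerate}
\item For each $a$ there is $C$ such that $\kappa\mu_j^{-s(\mu_j)}\ge e^{-CL}$ whenever $\mu_j\le\lambda^a$.
\item $\|\chi_{y,\rho}\|_H\le e^{CL}$ for $\rho=\lambda^{-10}$.
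\end{enumerate}
\end{lem}

\begin{proof}
By (S0), $s(\lambda^a)\le s(\lambda)+C(a)$, which gives (1). It also bounds the part of $\|\chi_{y,\rho}\|_H$ with $\mu_j\le\rho^{-2}$. For $\mu\ge\rho^{-2}$, take $l=4\lceil s(2\mu)\rceil+4\le10s(\mu)$. The part with $\mu\le\mu_j<2\mu$ has norm at most
$$\kappa^{-1}(2\mu)^{s(2\mu)}\Gamma_l(\rho\mu)^{-l}\le\kappa^{-1}\Gamma_l\,\mu^{2s(2\mu)-l/2}\le\kappa^{-1}\mu^{-1}.$$
Sum over dyadic $\mu$.
\end{proof}

\subsection{Conventions}

Since $\sigma\in C^2$ almost surely, it is enough to work on the event $\|\sigma\|_{C^2}\le K$ for a fixed $K$. Let $\kcal$ be the set of metrics $e^{2\sigma}g_0$ with $\|\sigma\|_{C^2}\le K+1$. Constants $C,c>0$ are uniform over $\kcal$, do not depend on $\lambda$, and may vary from one occurrence to the next. Note that $\lambda^C\le e^{CL}$.

A metric in $\kcal$ has at most $C\lambda^n$ eigenvalues below $10\lambda^2$. By elliptic estimates, the corresponding $L^2$-normalized eigenfunctions have $C^2$ norm at most $\lambda^C$. In \S\S\ref{SPACING}--\ref{DOUBLING}, $\lambda$ is a large power of $2$, and eigenvalues of size about $\lambda^2$ are denoted $E$.

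\subsection{Harmonic extensions}

If $\Delta_g\phi=E\phi$, its {\it lift} $u(x,t)=e^{t\sqrt E}\phi(x)$ is harmonic for $g+dt^2$. In a chart of dimension $d=n+1$ it solves
\begin{equation}\label{DIV}
\dv(A\nabla u)=0,\qquad A=\sqrt{\det g}\,(g^{-1}\oplus1).
\end{equation}
Applying Theorem \ref{THREE} to the lift gives the Donnelly--Fefferman bound
\begin{equation}\label{DFB}
\sup_{B(x,\rho)}|\phi|\ge(\rho/C)^{C\lambda}\qquad(\|\phi\|_{L^2}=1,\ E\le4\lambda^2,\ \rho\le1).
\end{equation}

We also need a local solution with prescribed $1$-jet.

\begin{lem}\label{PSI}
Let $g\in\kcal$, $y\in M$ and $E\in[\lambda^2,4\lambda^2]$. There is a solution of $\Delta_g\psi=E\psi$ on $B(y,3r)$ with $\psi(y)=1$, $\nabla\psi(y)=0$ and $\|\psi\|_{C^2}\le C\lambda^2$.
\end{lem}

\begin{proof}
Choose coordinates with $g(y)=I$ and dilate them by $\lambda$. Put $k=\sqrt E/\lambda$. On the ball of radius $R=CL$, the operator $\lambda^{-2}(\Delta_g-E)$ differs from $-\sum\partial_i^2-k^2$ by a second order operator whose coefficients have $C^{1/2}$ norm at most $CR/\lambda$. Extension followed by convolution with a fundamental solution is a right inverse $C^{1/2}\to C^{2,1/2}$ of the flat operator on this ball, with norm at most $R^C$. Since $R^C/\lambda\to0$, a Neumann series corrects $\cos kx_1,\sin kx_1,\dots,\sin kx_n$ to exact solutions, with errors $o(1)$ in $C^2$. A bounded linear combination of these has the required jet.
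\end{proof}

\section{\label{SPACING}Level spacing: Proof of Theorem \ref{GROWTH}(1)}

By the Borel--Cantelli lemma over dyadic $\lambda$, it suffices to prove the following.

\begin{prop}\label{GAP}
There is $C_1$ such that, with $\gamma=e^{-C_1L}$, the following event has probability at most $\lambda^{-1}$: $\|\sigma\|_{C^2}\le K$, and $\Delta_g$ has two eigenvalues in $[\lambda^2/2,5\lambda^2]$, counted with multiplicity, within $\gamma$ of each other.
\end{prop}

\subsection{Minami's estimate}

\begin{lem}\label{MINAMI}
Let $v_1,\dots,v_N\in\R^D$ satisfy $\sum v_av_a^T\ge\frac12 I$. Let $H=H_0-\sum\zeta_av_av_a^T$, where $H_0$ is a fixed symmetric matrix and the $\zeta_a$ are independent standard Gaussians. The probability that $H$ has two eigenvalues in an interval $J$ is at most $4N^2|J|^2$.
\end{lem}

\begin{proof}
Let $n_J$ be the number of eigenvalues in $J$, and put $w_a=\langle v_a,1_J(H)v_a\rangle$. Then $n_J\le2\sum w_a$. The spectral averaging formula for rank one perturbations gives $\int_\R w_a\,d\zeta_a\le|J|$, so $\E n_J\le2N|J|$. Let $n_J^a$ be the count after $\zeta_a$ is replaced by an independent copy. By interlacing, $n_J-1\le n_J^a$. Since $n_J^a$ does not depend on $\zeta_a$,
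$$\E\,n_J(n_J-1)\le2\sum_a\E\,(w_an_J^a)\le2N|J|\,\E n_J\le4N^2|J|^2.\qedhere$$
\end{proof}

\subsection{Proof of Proposition \ref{GAP}}

Let $\Lambda$ be a power of $\lambda$, fixed below, and let $W$ be the span of the $e_j$ with $\mu_j\le\Lambda$. We then take $t=e^{-CL}$ with $C$ large in terms of the exponent of $\Lambda$. By Lemma \ref{CM}(1) we may write
$$\sigma=\sigma'+tY,$$
where $Y$ is a standard Gaussian vector of $W\subset L^2(g_*)$, independent of $\sigma'$. We discard the event $\|Y\|_{C^2}>\Lambda^C$, of probability at most $\lambda^{-2}$. We condition on $\sigma'$, and may assume that $g'=e^{2\sigma'}g_0\in\kcal$. Let $E_1,\dots,E_D$ be the eigenvalues of $\Delta'=\Delta_{g'}$ below $10\lambda^2$. Let $\phi_1,\dots,\phi_D$ be corresponding orthonormal eigenfunctions and $\Pi$ the projection onto their span.

\medskip\noindent{\it Step 1: reduction to a matrix.}
Suppose that $\Delta_g$ has two eigenvalues in $[\lambda^2/2,5\lambda^2]$ within $\gamma\le t$ of each other. By the min-max principle they lie within $t\Lambda^C$ of some $E_k$. Put
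$$T=2E_k+\tfrac{n-2}2\Delta'\ \ge 1,\qquad [f]=\Big(\int\phi_i\phi_j\,Tf\,dV_{g'}\Big)_{i,j\le D}.$$
Let $\eta=tY$ and $w=e^{(n-2)\eta/2}$. If $\Delta_g\phi=E\phi$, then $\tilde\phi=w\phi$ satisfies
$$\big(\Delta'-w^{-1}\Delta'w-Ee^{2\eta}\big)\tilde\phi=0 .$$
For each of our two normalized eigenfunctions, expanding in $\eta$ gives
$$\|(\Delta'-E-T\eta)\tilde\phi\|_{L^2}\le t^2\Lambda^C ,$$
where $T\eta$ acts by multiplication. Applying $1-\Pi$ shows that $\|(1-\Pi)\tilde\phi\|\le t\Lambda^C$. Applying $\Pi$ then shows that $\Pi\tilde\phi$ is an approximate eigenvector of
$$H_k=\operatorname{diag}(E_i)-t[Y],$$
with eigenvalue $E$ and error $t^2\Lambda^C$. The two vectors $\Pi\tilde\phi$ are nearly orthonormal. So $H_k$ has two eigenvalues within $C(\gamma+t^2\Lambda^C)$ of each other.

\medskip\noindent{\it Step 2: rank one directions.}
Partition $M$ into $N\le\lambda^C$ cells of diameter at most $\lambda^{-C'}$, with $g'$-volumes $m_a$ and marked points $x_a$. Put $v_a=\sqrt{m_a}\,(\phi_i(x_a))_{i\le D}$. If $C'$ is large, then $\|\sum v_av_a^T-I\|\le\frac12$, because these are Riemann sums for $\int\phi_i\phi_j\,dV_{g'}$.

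Let $b_a$ be the multiple of $\chi_{x_a,\rho}$ with $\int b_a\,dV_{g'}=m_a$, and let $f_a$ be the $L^2(g_*)$-orthogonal projection of $T^{-1}b_a$ onto $W$. Since $T^{-1}$ is bounded on $H^1$,
$$\|f_a\|_{L^2}\le\rho^{-C},\qquad \|f_a-T^{-1}b_a\|_{L^2}\le\rho^{-C}\Lambda^{-1}.$$
We have $[f_a]_{ij}=\int f_a\,T(\phi_i\phi_j)\,dV_{g'}$, and hence
$$\|[f_a]-v_av_a^T\|\le\lambda^C(\rho+\rho^{-C}\Lambda^{-1}).$$
Let $q$ be a large integer. Choose first $\rho^{-1}$ and then $\Lambda$ as powers of $\lambda$ so that the right side is at most $\lambda^{-q}$. These choices are uniform over $\kcal$, so $W$ does not depend on $\sigma'$.

Let $\epsilon$ be a negative power of $\lambda$ with $\epsilon^2\sum\|f_a\|_{L^2}^2\le1$. Given $\sigma'$ and $k$, we may write $Y=Y'+\epsilon\sum\zeta_af_a$, where the $\zeta_a$ are standard Gaussians, independent of each other and of $Y'$. Condition on $Y'$ as well. Outside an event of probability $O(e^{-\lambda})$, all $|\zeta_a|\le\lambda$. Then $H_k/(t\epsilon)$ is within $\delta=N\lambda^{1-q}$ of
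$$H=H_0-\sum\zeta_av_av_a^T,$$
where $H_0$ is fixed by the conditioning.

\medskip\noindent{\it Step 3: conclusion.}
Take $t$ so small that $t^2\Lambda^C\le t\epsilon\delta$, and $C_1$ so large that $\gamma\le t\epsilon\delta$. By Step 1, $H$ has two eigenvalues within $C\delta$ of each other. All eigenvalues of $H$ lie within $2\lambda$ of the spectrum of $H_0$. So the pair lies in one of $CD\lambda/\delta$ fixed intervals of length $C\delta$. By Lemma \ref{MINAMI} this has probability at most $CD\lambda N^2\delta$. Summing over $k$ gives $CD^2N^3\lambda^{2-q}$. As $D$ and $N$ do not depend on $q$, this is at most $\lambda^{-2}$ for large $q$. \qed

\section{\label{DOUBLING}Growth of eigenfunctions: Proof of Theorem \ref{GROWTH}(2)}

Let $\ncal$ be a $\lambda^{-10}$-net of $M$ with at most $\lambda^C$ points. Let $a,a'$ be large constants. Fix an index $j$ and points $x,y\in\ncal$ at distance at most $4r$. We call $\sigma$ {\it bad} for $(j,x,y)$ if the following hold.
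\begin{itemize}
\item $\|\sigma\|_{C^2}\le K$. The $j$th eigenvalue $E$ of $e^{2\sigma}g_0$ lies in $[\lambda^2,4\lambda^2]$,  at distance at least $\gamma$ from the other eigenvalues.
\item Its normalized eigenfunction $\phi$ and the number $m=|\phi(y)|$ satisfy
\begin{equation}\label{BAD}
0<m\le e^{-aL},\qquad \sup_{B(y,\lambda^{-3}/2)}|\phi|\le6m,\qquad \sup_{B(x,r/2)}|\phi|\le e^{-a'L}m .
\end{equation}
\end{itemize}

\subsection{The wave scattered by a bump}

Put $\rho=\lambda^{-10}$ and $f=\chi_{y,\rho}$.

\begin{prop}\label{SCATTER}
There are constants $a,C_2,C_3$, independent of $a'$, with the following property. If $\sigma$ and $\sigma+\tau f$ are both bad for $(j,x,y)$ and $|\tau|\le\tau_0:=e^{-C_2L}$, then
$$|\tau|\le\tau_1:=e^{(C_3-a')L}.$$
\end{prop}

\begin{proof}
Let $\tau\ne0$. Let $g,E,\phi,m$ correspond to $\sigma$, and write $\Delta_\tau$ and $dV_\tau$ for the Laplacian and volume form of $g_\tau=e^{2\tau f}g$. By (\ref{BAD}) and elliptic estimates, $|\nabla\phi|\le C\lambda^3m$ on $B(y,\rho)$. Hence the source
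$$F:=(\Delta_\tau-E)\phi=(e^{-2\tau f}-1)E\phi-(n-2)\tau e^{-2\tau f}\,\nabla f\cdot\nabla\phi$$
is supported in $B(y,\rho)$ and satisfies $|F|\le\lambda^C|\tau|m$.

\medskip\noindent{\it Step 1: upper bound for the scattered wave.}
The eigenvalues of $g_\tau$ in our range differ from those of $g$ by at most $C\lambda^2|\tau|$. So if $C_2$ is large, the $j$th eigenvalue $E_\tau$ is the only one within $\gamma/2$ of $E$. Let $\phi_\tau$ be the $L^2(g_\tau)$-projection of $\phi$ onto its eigenspace, and put $v=\phi-\phi_\tau$. Then
\begin{equation}\label{VEQ}
(\Delta_\tau-E)v=F-(E_\tau-E)\phi_\tau ,
\end{equation}
and $(E_\tau-E)\phi_\tau$ is the projection of $F$ onto the same eigenspace. Thus $\|v\|_{L^2}\le2\gamma^{-1}\|F\|_{L^2}$, and the right side of (\ref{VEQ}) is at most $\lambda^C|\tau|m$ pointwise. Elliptic estimates give
\begin{equation}\label{VUP}
\sup_M|v|\le e^{CL}|\tau|m .
\end{equation}
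For $C_2$ large this is at most $m$. Then $|\phi_\tau|\le7m$ on $B(y,\rho)$, and $\frac12\le\|\phi_\tau\|_{L^2}\le2$. From $(E_\tau-E)\|\phi_\tau\|^2=\langle F,\phi_\tau\rangle$ we obtain
\begin{equation}\label{SHIFT}
|E_\tau-E|\le\lambda^C|\tau|m^2 .
\end{equation}

\medskip\noindent{\it Step 2: the source radiates.}
Let $\psi$ be given by Lemma \ref{PSI} for $g_\tau$, $y$ and $E$. Comparing the weak forms of the equation for $g_\tau$ and for $g$, we find
$$\int\psi F\,dV_\tau=\int\Big[(e^{(n-2)\tau f}-1)\nabla\phi\cdot\nabla\psi-E(e^{n\tau f}-1)\phi\psi\Big]dV_g .$$
On $B(y,\rho)$ we have $\psi=1+o(1)$, $\phi=\phi(y)(1+o(1))$ and $|\nabla\phi\cdot\nabla\psi|\le C\lambda^5\rho\,m$. So the second term dominates, and
$$\Big|\int\psi F\,dV_\tau\Big|\ge\lambda^{-C}|\tau|m .$$
Let $\beta$ be a cutoff function equal to $1$ on $B(y,r)$ and supported in $B(y,2r)$. By (\ref{VEQ}),
$$\int v\,(\Delta_\tau-E)(\beta\psi)\,dV_\tau=\int\psi F\,dV_\tau-(E_\tau-E)\int\beta\psi\phi_\tau\,dV_\tau .$$
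By (\ref{SHIFT}) the last term is at most $\lambda^C|\tau|m^2$, which is negligible if $a$ is large. The function $(\Delta_\tau-E)(\beta\psi)$ is bounded by $\lambda^C$ and vanishes on $B(y,r)$. Therefore
\begin{equation}\label{VLOW}
\sup_{B(y,2r)\setminus B(y,r)}|v|\ge\lambda^{-C}|\tau|m .
\end{equation}

\medskip\noindent{\it Step 3: the wave reaches $B(x,r/2)$.}
The function
$$U=e^{t\sqrt E}\phi-e^{t\sqrt{E_\tau}}\phi_\tau$$
is harmonic for $g+dt^2$ in $\ocal=(B(y,6r)\setminus\overline{B(y,r/100)})\times(-r,r)$, because $g_\tau=g$ there. By (\ref{SHIFT}),
\begin{equation}\label{UV}
U=e^{t\sqrt E}\big(v+O(\lambda^C|\tau|m^2)\big)\qquad(|t|\le r),
\end{equation}
and $e^{|t|\sqrt E}\le e^{2L}$. By (\ref{VUP}), $\sup_\ocal|U|\le e^{CL}|\tau|m$.

Let $\ocal'=(B(y,5r)\setminus\overline{B(y,r/50)})\times(-r/2,r/2)$. Since $U=v$ at $t=0$, (\ref{VLOW}) gives $\sup_{\ocal'}|U|\ge\lambda^{-C}|\tau|m$. Choose a ball $b$ of radius $r/20$ in $\ocal'\cap(B(x,r/2)\times\R)$. The set $\ocal$ is connected because $n\ge2$. After rescaling by $r$, Theorem \ref{THREE}(1) gives
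$$\sup_b|U|\ge e^{-CL}|\tau|m .$$
None of the constants so far depends on $a$ or $a'$. So for $a$ large, (\ref{UV}) yields
$$\sup_{B(x,r/2)}|v|\ge3e^{-C_3L}|\tau|m .$$

On the other hand, $\phi_\tau$ is a $j$th eigenfunction for $\sigma+\tau f$, which is bad, and $|\phi_\tau(y)|\le2m$. The last inequality of (\ref{BAD}), for both $\phi$ and $\phi_\tau$, gives $\sup_{B(x,r/2)}|v|\le3e^{-a'L}m$. The proposition follows.
\end{proof}

\subsection{Bad metrics are rare}

By Lemma \ref{CM}(2) we may increase $C_2$ so that $\tau_0\|f\|_H\le1$. Write $\sigma=\sigma^\perp+\tau f$, where $\tau$ is a Gaussian of variance $\|f\|_H^{-2}$ independent of $\sigma^\perp$. Fix $\sigma^\perp$. By Proposition \ref{SCATTER}, the set of $\tau$ for which $\sigma$ is bad meets each interval of length $\tau_0$ in a set of measure at most $\tau_1$. The standard deviation of $\tau$ is at least $\tau_0$. Summing over such intervals gives
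$$\Pb\big(\sigma\text{ is bad for }(j,x,y)\big)\le C\tau_1/\tau_0=Ce^{(C_2+C_3-a')L}.$$
There are at most $\lambda^C$ triples $(j,x,y)$. Fix $a'$ so large that the sum over all triples is at most $\lambda^{-1}$. Almost surely on $\{\|\sigma\|_{C^2}\le K\}$, for all large dyadic $\lambda$, the spacing bound of Proposition \ref{GAP} holds and $\sigma$ is bad for no triple.

\subsection{End of the proof}

Take such a $\lambda$ and a normalized eigenfunction $\phi$ with $E\in[\lambda^2,4\lambda^2]$. Let $x\in\ncal$, and let $S=|\phi(y_0)|$ be the maximum of $|\phi|$ on $\overline{B(x,3r)}$. By (\ref{DFB}), $S\ge e^{-\lambda^{3/2}}$.

Let $y_1$ maximize $|\phi(z)|\exp(-\lambda^3\operatorname{dist}(z,y_0))$ over $z\in M$. Then $|\phi(y_1)|\ge S$, and $\operatorname{dist}(y_1,y_0)\le\lambda^{-1}$ because $|\phi|\le\lambda^C$. Moreover $|\phi|\le e|\phi(y_1)|$ on $B(y_1,\lambda^{-3})$. Let $y\in\ncal$ be nearest to $y_1$. By the gradient estimate, $m=|\phi(y)|\ge|\phi(y_1)|/2\ge S/2$. So the middle inequality of (\ref{BAD}) holds, and $\operatorname{dist}(x,y)\le4r$.

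If $m\le e^{-aL}$, then since $\sigma$ is not bad,
$$\sup_{B(x,r/2)}|\phi|>e^{-a'L}S/2 .$$
If $m>e^{-aL}$, apply Theorem \ref{THREE}(1) to the lift of $\phi$ on $B(y,6r)\times(-r,r)$, where it is bounded by $e^{CL}$. This gives $\sup_{B(x,r/2)}|\phi|\ge e^{-CL}$, and $S\le\lambda^C$. In both cases
$$\sup_{B(x,3r)}|\phi|\le e^{CL}\sup_{B(x,r/2)}|\phi|\qquad(x\in\ncal).$$
The numbers $L$ and $r$ change by bounded factors when $\lambda$ is replaced by $\sqrt E$. So this inequality, iterated a bounded number of times, gives Theorem \ref{GROWTH}(2). \qed

\section{Zeros of solutions with nearly analytic coefficients}

This section is deterministic. Let $u\not\equiv0$ solve $\dv(A\nabla u)=0$ in a domain of $\R^d$, with $A$ symmetric, uniformly elliptic and Lipschitz. For a small cube $q$ of side $\ell(q)$, define the doubling index
\begin{equation}\label{INDEX}
N(q)=\sup_{x\in q,\ \rho\le\ell(q)}\log\frac{\sup_{B(x,10d\rho)}|u|}{\sup_{B(x,\rho)}|u|}.
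\end{equation}
It is monotone under inclusion of cubes.

We say that $A$ is {\it $P$-analytic} on a cube $Q$ if the following holds for every subcube $q$, rescaled to the unit cube centered at $0$. There is a symmetric matrix function $A_0$, holomorphic on $\{z\in\C^d:|z|<10d\}$ and real at real points, such that
$$|A_0(z)-A(0)|\le c_0,\qquad \|A-A_0\|_{C^1(|x|<10d)}\le e^{-P}.$$
Here $c_0$ is a fixed small constant depending on the ellipticity. We assume that this holds and that $P$ is large.

\begin{lem}\label{APPROX}
Let $q\subset Q$ be rescaled to the unit cube, and normalize $\sup_{|x|<5d}|u|=1$. There is a function $u_0$, holomorphic and bounded by $C$ in a complex $c$-neighborhood of $q$ and real at real points, with $\|u-u_0\|_{C^1(q)}\le Ce^{-P}$. There is also a real polynomial $p$ of degree at most $CP$ with $\|u-p\|_{C^1(q)}\le Ce^{-P}$.
\end{lem}

\begin{proof}
Let $u_0$ solve $\dv(A_0\nabla u_0)=0$ in $|x|<4d$, with the boundary values of $u$. Then $\dv(A_0\nabla(u-u_0))=\dv((A_0-A)\nabla u)$, and the Schauder estimates give the first bound. Interior analytic regularity \cite{MN} gives the holomorphic extension. The Chebyshev expansion of $u_0$ on $q$ therefore converges exponentially fast in $C^1$, and we truncate it to obtain $p$.
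\end{proof}

\subsection{The upper bound}

We use twice the following covering principle. Suppose that, for each cube $q$ of some class, $Z_u\cap q$ is covered by a set of $\hcal^{d-1}$-measure at most $b\,\ell(q)^{d-1}$ together with cubes $q_i$ of the same class, where $\sum\ell(q_i)^{d-1}\le\frac12\ell(q)^{d-1}$. Then
\begin{equation}\label{COVER}
\hcal^{d-1}(Z_u\cap q)\le2b\,\ell(q)^{d-1}.
\end{equation}
Indeed, iterate the covering. The points that lie in a cube of every generation form a set of zero $(d-1)$-dimensional content, hence of zero measure.

\begin{prop}\label{UPPER}
There are $C$ and $\alpha\ge1$ such that, if $N\ge P$ and $N(Q)\le N$, then
$$\hcal^{d-1}(Z_u\cap Q)\le CP\,(N/P)^\alpha\,\ell(Q)^{d-1}.$$
\end{prop}

\begin{proof}
Let $G(N)$ be the supremum of $\hcal^{d-1}(Z_u\cap q)/\ell(q)^{d-1}$ over cubes $q\subset Q$ with $N(q)\le N$. We first show that $G(\theta P)\le CP$ for a small constant $\theta$.

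Take $q$ with $N(q)\le\theta P$ that meets $Z_u$, and normalize as in Lemma \ref{APPROX}. Then $\sup_q|u|\ge e^{-\theta P}$, and so $\sup_q|\nabla u|\ge ce^{-\theta P}$. Let $\epsilon=Ce^{-P}$ be the error of $p$, and put
$$X=\{x\in q:|\nabla u(x)|\le2\sqrt d\,\epsilon\}.$$
Let $m_0>0$ be a small dimensional constant. If $X$ had $(d-1)$-dimensional content at least $m_0$, Theorem \ref{SMALL}(2) would give $\sup_q|\nabla u|\le Ce^{-\nu P}$. This is impossible for $\theta\le\nu/2$ and $P$ large. So $X$ is covered by dyadic subcubes $q_i$ of $q$ with $\sum\ell(q_i)^{d-1}\le\frac12$. They all satisfy $N(q_i)\le\theta P$.

Outside $X$ the zero set is a $C^1$ hypersurface. At each of its points there is an $i$ with $|\partial_iu|\ge|\nabla u|/\sqrt d>2\epsilon$, and then $|\partial_ip|>\epsilon$. On a line in the $i$th coordinate direction, the set $\{|\partial_ip|>\epsilon\}$ consists of at most $CP$ intervals, and $u$ is strictly monotone on each of them. So the line contains at most $CP$ such zeros. The area formula gives $\hcal^{d-1}(Z_u\cap q\setminus X)\le CP$. By (\ref{COVER}), $G(\theta P)\le CP$.

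Now let $N(q)\le N$ with $N\ge\theta P$, and divide $q$ into $J^d$ subcubes as in Theorem \ref{LOG}. The subcubes of index at most $N/2$ contribute at most $JG(N/2)\ell(q)^{d-1}$. The others have index at most $N$ and satisfy $\sum\ell(q_i)^{d-1}\le\frac12\ell(q)^{d-1}$. By (\ref{COVER}), $G(N)\le2JG(N/2)$. Iterating this inequality proves the proposition.
\end{proof}

\subsection{The lower bounds}

\begin{prop}\label{LOWER}
Let $u$ be the lift of an eigenfunction of frequency $\lambda$. Suppose that $N(Q)\le C_0P$ and $C_0^{-1}P\le\lambda\ell(Q)\le C_0P$. Then, with $c>0$ depending on $C_0$,
$$\hcal^{d-1}(Z_u\cap Q)\ge c\lambda\ell(Q)^d,\qquad \Vol(Q\cap\{\pm u>0\})\ge c\,\ell(Q)^d .$$
\end{prop}

\begin{proof}
Let $\theta$ be small. Applying Theorem \ref{LOG} a bounded number of times, we find $q\subset Q$ with $\ell(q)\ge c\ell(Q)$ and $N(q)\le\theta P$. Normalize as in Lemma \ref{APPROX}. There is a point $z_0$ with $|z_0|\le\frac14$ and $|u(z_0)|\ge e^{-2\theta P}$.

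Apply Theorem \ref{DFP} to $(u_0/u_0(z_0))^2$ on a complex ball of fixed small radius about $z_0$, with $\mu=P$. We obtain a cube $R\subset q$ of fixed size, which we divide into cubes $R_i$. We take their sides, in the original scale, to be a large constant times $1/\lambda$. Every ball of radius $C/\lambda$ in $M$ meets $Z_\phi$, so we may assume that each concentric cube $\frac18R_i$ contains a zero of $u$.

Outside a set of measure at most $8^{-d}|R|/10$, the function $u_0^2$ is comparable on each $R_i$ to its average over $R_i$. If $\theta$ is small enough, Theorem \ref{SMALL}(1) shows that $|u|\ge e^{-P/2}$ outside another set of at most this measure. So at least half of the cubes $R_i$ have a point $z\in\frac18R_i$ lying in neither set. Since $|u-u_0|\le Ce^{-P}$, the average of $u^2$ over such an $R_i$ is at most $Cu(z)^2$. Hence
$$\sup_{\frac12R_i}|u|\le C|u(z)| .$$

Say $u(z)>0$, and let $-m$ be the minimum of $u$ on $\frac14R_i$. Harnack's inequality for $u+m$, at $z$ and at a zero in $\frac18R_i$, gives $m\ge cu(z)$. By the gradient estimate, $\frac12R_i$ contains two balls of radius $c/\lambda$ (in the original scale) on which $u$ has opposite signs. Every segment joining them meets $Z_u$, so $\hcal^{d-1}(Z_u\cap\frac12R_i)\ge c\lambda^{1-d}$. There are at least $c(\lambda\ell(Q))^d$ such cubes, and summing over them proves both bounds.
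\end{proof}

\section{Nodal sets: Proof of Theorem \ref{MAIN} and Corollary \ref{PREV}}

Fix a metric $g$ for which Theorem \ref{GROWTH} holds. Let $\phi$ be an eigenfunction of large frequency $\lambda$, with lift $u$. Let $Q'$ be a coordinate cube in $M$ whose side $\ell$ is a fixed small multiple of $r$, and put $Q=Q'\times[0,\ell]$.

Iterating Theorem \ref{GROWTH}(2), and using $e^{\lambda r}=e^L$, we see that $u$ grows by at most $e^{CL}$ between concentric balls of radii $C'r$ and $C''r$. By Theorem \ref{THREE}(2),
\begin{equation}\label{NQ}
N(Q)\le CL .
\end{equation}

\begin{lem}\label{FLAT}
For any $C^2$ metric and large $\lambda$, the matrix $A$ of (\ref{DIV}) is $P$-analytic on $Q$ with $P=\frac12\log\lambda$. In a smooth ensemble, almost surely for large $\lambda$, it is $P$-analytic with $P=L/10$.
\end{lem}

\begin{proof}
For the first statement take $A_0=A(0)$. The error is at most $Cr\le\lambda^{-1/2}$.

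For the second, put $k=\lfloor s(\lambda)\rfloor-2n-5$. Almost surely $|\xi_j|\le\Xi\mu_j$ for all $j$, with $\Xi$ finite. For $1\le l\le k$,
$$\|\sigma\|_{C^l}\le\kappa\,\Xi\,\Gamma_l\sum_j\mu_j^{\,l+n+1-s(\mu_j)} .$$
If $\mu_j\ge\lambda^{1/8}$, then $s(\mu_j)\ge s(\lambda)-3$ and the $j$th term is at most $\mu_j^{-n-1}$. Otherwise it is at most $\lambda^{l/8}\mu_j^{-n-1}$. So by (S1) and (S2), the $C^l$ norms of $\sigma$ and $g_0$ are at most $\lambda^{l/3}$ for large $\lambda$.

The matrix $A$ is an analytic function of $\sigma$ and the entries of $g_0$, and $k=O(\log\log\lambda)$. The chain rule therefore gives
$$\|A\|_{C^l}\le(Cl)^{Cl}\lambda^{l/3}\le\lambda^{l/2}\qquad(1\le l\le k).$$
Let $A_0$ be the Taylor polynomial of $A$ of degree $k-1$ at the center of $q$. Since $\ell(q)\le\lambda^{-3/4}$, its rescaled homogeneous part of degree $l\ge1$ is at most $(C\lambda^{-1/4})^l$ on $|z|<10d$. The remainder has rescaled $C^1$ norm at most $(C\lambda^{-1/4})^k\le e^{-L/10}$.
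\end{proof}

\subsection{Proof of Theorem \ref{MAIN}}

In either ensemble, Lemma \ref{FLAT} provides a $P$ comparable to $L$, and hence to $\lambda\ell$. By (\ref{NQ}), Propositions \ref{UPPER} and \ref{LOWER} apply with $N/P$ bounded. Since $Z_u=Z_\phi\times\R$ and $u$ has the sign of $\phi$, they give
$$c\lambda\ell^n\le\hcal^{n-1}(Z_\phi\cap Q')\le C\lambda\ell^n,\qquad \Vol(Q'\cap\{\pm\phi>0\})\ge c\ell^n .$$
A ball $B$ of radius at least $r$ is covered by $C\Vol(B)\ell^{-n}$ such cubes, and contains $c\Vol(B)\ell^{-n}$ disjoint ones. The theorem follows. \qed

\subsection{Proof of Corollary \ref{PREV}}

Multiplying the metric by $e^{2\sigma}$ translates $h$ by $2\sigma I$. For a given $s$, the metrics that satisfy the conclusions of Theorem \ref{GROWTH} form a Borel set. That theorem holds for every $g_0$, so this set is prevalent in any of our function spaces that carries the law of $\sigma$.

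For $C^k$ metrics take $s=k+2n+1$. The proof of Theorem \ref{MAIN} applies to every metric in the prevalent set.

For $C^\infty$ metrics take $s\to\infty$ satisfying (S0) and (S1), with $s(\lambda)^{\alpha}\le\omega(\lambda)$ for large $\lambda$. This choice does not depend on $g_0$. Apply Proposition \ref{UPPER} with $P=\frac12\log\lambda$ and $N=CL$, and sum over $Cr^{-n}$ cubes. We obtain
$$\hcal^{n-1}(Z_\phi)\le C\lambda\,s(\lambda)^{\alpha-1},$$
which is at most $\lambda\omega(\lambda)$ for large $\lambda$. \qed

\section{\label{APP}Appendix on unique continuation theorems}

We collect the results quoted above. In the first three, $u$ solves $\dv(A\nabla u)=0$ in a bounded domain $\Omega\subset\R^d$, with $A$ symmetric, uniformly elliptic and Lipschitz. The constants depend on $A$ only through its ellipticity and Lipschitz constants, so they are uniform under rescaling of small regions.

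\begin{theo}[three balls and doubling; \cite{GL}, see also \cite{LM1,LM2}]\label{THREE}
\
\begin{enumerate}
\item If $\Omega'\Subset\Omega$ and $b\subset\Omega'$ is a ball, then
$$\sup_{\Omega'}|u|\le C(\sup_b|u|)^\theta(\sup_\Omega|u|)^{1-\theta},$$
where $C$ and $\theta\in(0,1)$ depend also on $\Omega$, $\Omega'$ and the radius of $b$.
\item If $\rho'\le\rho$, $\rho$ is small and $B(x,C\rho)\subset\Omega$, then
$$\log\frac{\sup_{B(x,2\rho')}|u|}{\sup_{B(x,\rho')}|u|}\le C+C\log\frac{\sup_{B(x,C\rho)}|u|}{\sup_{B(x,\rho)}|u|}.$$
\end{enumerate}
\end{theo}

\begin{theo}[{\cite[Theorem 5.1]{L1}}, in the form given in \cite{LM1}]\label{LOG}
There are an integer $J$ and a number $N_0$ with the following property. If a small cube $q$ with $20dq\subset\Omega$ is divided into $J^d$ equal subcubes, then at most $\frac12J^{d-1}$ of them have doubling index (\ref{INDEX}) greater than $\max(N(q)/2,N_0)$.
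\end{theo}

\begin{theo}[{\cite[Theorems 2.1 and 5.1]{LM1}}]\label{SMALL}
Let $X\subset\Omega'\Subset\Omega$ and $m_0>0$. There are $C$ and $\nu\in(0,1)$, depending also on $m_0$, $\Omega'$ and $\Omega$, such that:
\begin{enumerate}
\item if $X$ has Lebesgue measure at least $m_0$, then
$$\sup_{\Omega'}|u|\le C(\sup_X|u|)^\nu(\sup_\Omega|u|)^{1-\nu};$$
\item if $X$ has $(d-1)$-dimensional Hausdorff content at least $m_0$, then
$$\sup_{\Omega'}|\nabla u|\le C(\sup_X|\nabla u|)^\nu(\sup_\Omega|\nabla u|)^{1-\nu}.$$
\end{enumerate}
\end{theo}

\begin{theo}[{\cite[Proposition 5.11]{DF}}]\label{DFP}
There is a small cube $R\subset\R^d$ centered at $0$ with the following property. Let $F$ be holomorphic on $|z|<2$ in $\C^d$ and nonnegative at real points, with $F(0)=1$ and $|F|\le e^{a\mu}$. Divide $R$ into equal cubes $R_i$ whose side lies between $(a\mu)^{-1}$ and $a/\mu$. For each $\epsilon>0$ there is a set of measure at most $\epsilon$ outside which
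$$\Big|\log F(x)-\log\frac1{|R_i|}\int_{R_i}F\Big|\le C(a,\epsilon)\qquad(x\in R_i).$$
\end{theo}

\end{document}
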